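\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\hn}{\hat n}
\newcommand{\hf}{\tfrac12}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Em}{\mathrm{Em}}
\newcommand{\Ab}{\mathrm{Ab}}

\begin{document}
\title{Diffusion and Fick's Law for Interacting\\ Fermionic Quantum Walkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
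\maketitle

\begin{abstract}
We consider interacting fermionic quantum walkers on $\Z$, in three flavours with disjoint ranges of velocities. The dynamics is unitary, strictly local and translation invariant, with finitely many modes per site and no noise or disorder. We prove that the middle flavour diffuses: its Green--Kubo sum converges to a constant $0<D<\infty$, and its density correlation converges under diffusive scaling to the heat kernel with coefficient $D$. A sample of length $L$ in contact with reservoirs at its ends thermalizes from any state at a rate at least $c/L^2$. In linear response it obeys Fick's law with the same $D$. The results hold at all densities in $(0,1)$, for generic density-density interactions of any strength outside a discrete set. In particular, arbitrarily weak collisions turn ballistic walkers into diffusive ones.
\end{abstract}

\section{Introduction}

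Hamza and Joye \cite{HJ} proposed ensembles of fermionic quantum walkers as quantum relatives of the exclusion processes of nonequilibrium statistical mechanics, and proved thermalization results for a finite sample coupled to a reservoir. Correlated, multiple and bosonic reservoirs were treated later \cite{Ra,AJR,BJS}. In all these works the uncoupled sample consists of free walkers. Free walkers lack the main feature of exclusion processes, which is diffusion. They are ballistic if the coins are constant, and localized in one dimension if the coins are random \cite{JM}. This raises the question whether collisions between the walkers produce the heat equation and Fick's law.

The question is an instance of an old problem, that of deriving normal transport from a reversible dynamics \cite{BLR}. Much is known when noise acts in the bulk \cite{Va,BO}. Without noise there are results for weakly coupled chaotic maps \cite{BK}, for independent particles in a random environment \cite{Le}, and for special integrable systems \cite{MKP,XXZ}. For general quantum chains, the available arguments bound the diffusion constant from below \cite{Pr,Do}. Dual-unitary circuits are chaotic and solvable, but their local charges move ballistically \cite{BCP,FCB}; see \cite{HK} for recent extensions of this kind of solvability. We know of no earlier proof of diffusion for closed, translation invariant quantum chains of finite local dimension in which the interaction can be chosen freely within a natural family.

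Our model is a coined walk. In one time step the particles on each site collide, and then each internal state $\alpha$ moves by its velocity $v_\alpha$. There is a slow flavour $a$, with velocities $\pm1$, a flavour $b$ of faster right-movers, and a flavour $c$ of faster left-movers. The main example of a collision is
\begin{equation}\label{example}
G=\Gamma(C_b\oplus C_c)\,e^{-iH},\qquad
H=M(a_+^*a_-+a_-^*a_+)+\lambda\sum_{\{\alpha,\alpha'\}}q_{\alpha\alpha'}\,n_\alpha n_{\alpha'} .
\end{equation}
Here $C_b,C_c$ are arbitrary coins, $\Gamma$ denotes second quantization, and the real couplings $q_{\alpha\alpha'}$ join all pairs of internal states. The smallest case has four internal states, with velocities $\pm1,\pm3$. At $\lambda=0$ the slow flavour performs the usual coined walk.

We now describe the results, which apply to \eqref{example} for all $\lambda$ outside a discrete set (Proposition \ref{hubbard}). Let $S(x,t)$ be the normalized equilibrium density correlation of the slow flavour. Theorem \ref{heat} gives a constant $D\in(0,\infty)$ such that
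\[
\frac1{2t}\sum_xx^2S(x,t)\to D,\qquad
\sum_xS(x,t)\,g(x/\sqrt t)\to\int g(\xi)\,\frac{e^{-\xi^2/4D}}{\sqrt{4\pi D}}\,d\xi .
\]
A sample of length $L$ between two shift reservoirs thermalizes at a rate at least $c/L^2$ (Theorem \ref{therm}). Its conductance is asymptotic to $D/L$ and its stationary profile is linear (Theorem \ref{fick}). The fast flavours need not be an inert bath: with six internal states, they too have a conductivity bounded above and below (Proposition \ref{fast}).

The proof follows operators rather than states. Expand an operator in monomials. A fast factor that gets ahead of all the others never returns, so the evolution of the remaining monomials is a contraction. The resulting dissipation acts only at the two ends of a monomial. The interior is as complicated as in any interacting system, and could send weight back from long monomials to short ones. This is known as operator backflow \cite{vKPR}. In Section \ref{secends} we show that the dissipation controls the displacements of the last \emph{three} density factors of a monomial. Since $\Z^3$ is transient, this gives a Hardy inequality, whatever the interior does. In Section \ref{secD} this inequality excludes backflow from infinity and determines $D$. Sections \ref{secsample} and \ref{secmacro} contain the consequences.

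Several ingredients have precedents. Outgoing and incoming subspaces come from Lax and Phillips \cite{LPh}, and our assumption (A2) is a relative of dual unitarity. The picture of a conserved density that emits non-conserved operators was developed for random circuits in \cite{KVH,RPvK}. Pairing a corrector with an adjoint corrector is Tartar's method in homogenization \cite{Ta}.

The transport statements concern equilibrium correlations and linear response. We do not derive a nonlinear diffusion equation, and the separation of velocities is essential to the argument.

\subsection{Notation}

The internal states form a finite set $\{+,-\}\cup I_b\cup I_c$, with $I_b,I_c$ non-empty. All velocities are odd integers, with
\[
v_\pm=\pm1,\qquad v_\alpha\ge3\ \text{ on }I_b,\qquad v_\alpha\le-3\ \text{ on }I_c .
\]
The operators $a_{x,\alpha}$ satisfy the CAR, and $n_{x,\alpha}=a^*_{x,\alpha}a_{x,\alpha}$. We write $N_a,N_b,N_c$ for the numbers of particles of each flavour on one site, and $N_x=n_{x,+}+n_{x,-}$.

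Fix densities $\rho,\rho_b,\rho_c\in(0,1)$ for the three flavours. Let $\omega$ be the gauge invariant quasifree state in which all modes are independent, with these densities, and put $\langle A,B\rangle=\omega(A^*B)$. For a mode of density $r$, the operators
\[
1,\qquad \hn=\frac{n-r}{\sqrt{r(1-r)}},\qquad \frac{a}{\sqrt r},\qquad \frac{a^*}{\sqrt{1-r}}
\]
are orthonormal. We call the last three \emph{factors}, and the last two \emph{odd}. A \emph{monomial} is a product of factors of distinct modes, in a fixed order. The monomials form an orthonormal basis of $L^2(\omega)\simeq\bigotimes_x\fh$, where $\fh$ is the one-site algebra. We write $F(s)=\langle s,F\rangle$. The \emph{weight} of $F$ on a set of monomials is the sum of $|F(s)|^2$ over that set.

On $\fh$, let $E_b$ project on the monomials with no $b$-factor. Let $P_b$ project on the non-constant monomials made of $b$-factors only, which we call \emph{pure} $b$. Define $E_c,P_c$ likewise. Positive constants $c,C$ depend only on the model and the densities, unless indicated.

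\subsection{The Dynamics}

Let $G$ be a one-site unitary and let $\cG$ act as $A\mapsto GAG^*$ on every site. Let $\cS$ be the shift $a_{x,\alpha}\mapsto a_{x+v_\alpha,\alpha}$. One time step is $\cU=\cS\cG$. States evolve as $\mu\circ\cU^{-t}$ and observables as $A(t)=\cU^{-t}A$. As the velocities are odd, the sites with $x+t$ even and those with $x+t$ odd form two uncoupled copies of the same system. We keep the first, so that the sites at time $t$ are $\Lambda_t=2\Z+t$.

Throughout we make three assumptions on the one-site collision.
\begin{itemize}
\item[(A1)] $G$ commutes with $N_a$, $N_b$ and $N_c$.
\item[(A2)] $E_b\cG^{\pm1}P_b=0$ and $E_c\cG^{\pm1}P_c=0$.
\item[(A3)] Let $f\in\fh$ satisfy $E_cf=f$ and $E_b\cG f=\cG f$, or the same with $b$ and $c$ exchanged. Then $f$ commutes with $(-1)^{N_a}$. If moreover $f$ or $\cG f$ commutes with both $n_+$ and $n_-$, then $f$ is a function of $N_a$.
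\end{itemize}
By (A1), $\omega$ is invariant and $\cG,\cS$ are unitary on $L^2(\omega)$. By (A2), a pure fast operator keeps a factor of its flavour in a collision. Assumption (A3) is a genericity condition which excludes free walkers. All three are preserved by reflection, and by passing to the \emph{reversed walk} $\cS^{-1}\cG^{-1}$. Both operations exchange the roles of $b$ and $c$.

We place the slow modes on the edges $y\in\Z+\hf$. Before the collision at $x$, the modes $+$ and $-$ sit on the edges $x-\hf$ and $x+\hf$ along which they arrived. After it they sit on the edges along which they will leave. With this labelling, $\cS$ leaves slow factors in place and permutes the monomials up to signs. The map $\cG$ now includes an exchange of the two slow modes, which does not affect (A1)--(A3). The \emph{cell} $x\in\Lambda_t$ consists of the fast modes at $x$ and the edges $x\pm\hf$. The slow factor $\hn_y$ on the edge $y$ is called a \emph{marker}.

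\subsection{The reservoirs}

The sample of length $L$ consists of the sites $1,\dots,L$. Outside it we replace $G$ by the identity, so the two half lines are free shift reservoirs, as in \cite{HJ,AJR}. Initially the sample is in an arbitrary state. The reservoirs are in the state $\omega$, except that the slow density on the left is $\rho+\delta$.

Write the state of the sample as $\mu_t=\langle F_t,\cdot\,\rangle$. Let $P_L$ project on the monomials supported in the sample, and put $\cT=P_L\cU$. Modes that leave the sample never return, and a mode enters along the edge $\hf$ at every other step. Hence
\begin{equation}\label{ris}
F_{t+1}=(\cT F_t)\Big(1+1_{t\text{ even}}\,\frac{\delta\,\hn_{1/2}}{\sqrt{\rho(1-\rho)}}\Big).
\end{equation}

\subsection{The Flux}

For a sequence of vectors $F_t$, put $u_t(y)=F_t(\hn_y)$ and $u_t^+(y)=(\cG F_t)(\hn_y)$. For $x\in\Lambda_t$, define
\[
J(x,t)=u_t^+(x+\hf)-u_t(x+\hf),\qquad K(x,t)=u_t^+(x+\hf)-u_t(x-\hf).
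\]
Thus $J$ is the density carried across $x$ by the collision. The quantity $K$ is a discrete gradient. By (A1), $u$ changes by $K$ along a ray of velocity $1$ through $(x,t)$, and by $-K$ along a ray of velocity $-1$. The difference $u(x+\hf)-u(x-\hf)$ equals $K-J$ before the collision and $K+J$ after it.

\subsection{General properties}

Consider a non-constant monomial before a collision, and its first (leftmost) and last (rightmost) occupied cells. It is \emph{outgoing} if its last cell is pure $b$ or its first cell is pure $c$. It is \emph{incoming} if its last cell contains a $c$-factor or its first cell contains a $b$-factor. Otherwise it is \emph{closed}; both end cells then contain slow factors. Let $P$ project on the closed monomials.

\begin{lem}\label{lp}
The span of the outgoing monomials is invariant under $\cU$, and that of the incoming ones under $\cU^{-1}$. In both cases the end concerned moves outwards by at least $3$ at each step. If $F$ is orthogonal to $1$ and to the incoming monomials, then $P\cU^tF=(P\cU)^tPF$ and $P\cT^tF=(P\cT)^tPF$.
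\end{lem}
\begin{proof}
If the last cell $x$ is pure $b$, it still contains a $b$-factor after the collision, by (A2). The shift takes this factor to a cell $\ge x+3$, while all slow and $c$-factors end up in cells $\le x+1$. The other three cases are symmetric. It follows that $\cU^tF$ has no incoming component. Hence $(1-P)\cU^tF$ is outgoing and is annihilated by $P\cU$. The same applies to $\cT$, since $P_L$ is diagonal in the monomials.
\end{proof}

A \emph{solution} is a sequence $F_0,\dots,F_T$ of finite combinations of closed monomials such that
\[
F_{t+1}=P\cU F_t\quad\text{(on the line)},\qquad
F_{t+1}=P\cT F_t+\epsilon\,1_{t\text{ even}}\,\hn_{1/2}\quad\text{(in the sample)},
\]
where $\epsilon$ is a constant. Let $F^\sharp$ be $F$ with its components on single markers removed. The \emph{budget} of a solution is
\begin{equation}\label{budget}
\cE=\|F_0^\sharp\|^2+\|F_T^\sharp\|^2+\sum_{t<T}\|(\cU F_t-F_{t+1})^\sharp\|^2 .
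\end{equation}
The last sum is the weight discarded by the projections, single markers excepted.

\section{Dissipation at the Ends of a Monomial}\label{secends}

We begin with inequalities on one cell. Let $\fs\subset\fh$ be the space of functions of $N_a$ with mean zero. It is fixed pointwise by $\cG$, and is spanned by
\[
e_1=(\hn_{-1/2}+\hn_{1/2})/\sqrt2,\qquad e_2=\hn_{-1/2}\hn_{1/2}.
\]
Put $\nabla=(\hn_{1/2}-\hn_{-1/2})/\sqrt2$. Let $Q$ project on the orthogonal complement of $\fs$ in the span of the monomials with a slow factor and no $c$-factor. Define $Q^+$ in the same way, with $b$ in place of $c$. Both ranges contain $\nabla$. Let $O$ and $Z$ project on the monomials with exactly one and exactly two odd slow factors. By (A2), the operators
\[
\Em=\cG^{-1}(1-E_b)\cG-P_b,\qquad \Ab=(1-E_c)-\cG^{-1}P_c\cG
\]
are orthogonal projections. They measure the emission of $b$-factors and the absorption of $c$-factors.

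\begin{lem}\label{onesite}
On $\fh$ we have
\[
OE_c\le C(\Em+\Ab),\qquad Q+\cG^{-1}Q^+\cG\le C(\Em+\Ab+\cG^{-1}ZE_b\cG).
\]
\end{lem}
\begin{proof}
As $\fh$ is finite dimensional, it suffices to compare kernels. Let $\Em f=\Ab f=0$, and put $f'=f-P_bf-\cG^{-1}P_c\cG f$. Then $E_cf'=f'$ and $E_b\cG f'=\cG f'$. By (A2), the operators $OE_c$, $ZE_b\cG$, $Q$ and $Q^+\cG$ take the same values on $f$ and $f'$. By (A3), $Of'=O\cG f'=0$, which gives the first inequality. If also $ZE_b\cG f=0$, then $\cG f'$ has no odd slow factor, so it commutes with $n_\pm$. By (A3), $f'$ is a function of $N_a$, and $Qf'=Q^+\cG f'=0$.
\end{proof}

We now transport these inequalities past a bounded number of markers. The \emph{head} of a monomial is its rightmost cell that contains a factor other than a marker. Products of markers have no head. The \emph{level} of a monomial with a head is the number of markers in the cells to the right of the head. Let $d(s)$ be the distance from the head to the last occupied cell. Among the monomials of level $m$ we distinguish four sets:
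\begin{center}
\begin{tabular}{lll}
before a collision: & $\Out_m$: head pure $b$, & $\In_m$: head contains a $c$-factor;\\
after a collision: & $\Out^+_m$: head contains a $b$-factor, & $\In^+_m$: head pure $c$.
\end{tabular}
\end{center}
Let $\Pi_{m,x}$ project on the monomials whose part to the right of the cell $x$ is a product of exactly $m$ markers. For $A\ge0$ on $\fh$ with $A1=0$, put
\[
w_m(A,F)=\sum_x\langle F,A_x\Pi_{m,x}F\rangle .
\]
For fixed $m$, the terms with different $x$ involve orthogonal subspaces. Given a solution, define
\begin{align*}
R_m&=\sum_{t<T}\big[w_m(Q,F_t)+w_m(Q^+,\cG F_t)\big],\\
Y_m&=\sum_{t<T}\ \sum_{s\in\Out_m^+\cup\In_m^+}\frac{|\cG F_t(s)|^2}{(1+d(s))^2}.
\end{align*}
Let $X_m$ be the sum over $t<T$ of the weight of $\cG F_t$ on
\[
\{s\notin\Out_m^+:\cS s\in\Out_m\}\ \cup\ \{s\in\In_m^+:\cS s\notin\In_m\}.
\]

\begin{prop}\label{levels}
For every $m\ge0$ and every solution, $R_m+X_m+Y_m\le C_m\cE$.
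\end{prop}
\begin{proof}
We use induction on $m$, and call a quantity \emph{small} if it is at most $C_m\cE$. Two remarks will be used repeatedly. First, by \eqref{budget}, a bound summed over $t<T$ for $F_t^\sharp$ implies the same bound for $(\cU F_t)^\sharp$, up to a factor $2$ and a small term. The second remark is:
\begin{itemize}
\item[$(\star)$] Suppose that $\cS s$ has level $k$, that its head consists of $b$-factors and possibly markers, and that $s\notin\Out_k^+$. If the head contains a marker, it lies in the range of $Q$, and $s$ is controlled by $R_k$. Otherwise $s$ is counted in $X_k$.
\end{itemize}

\emph{Step 1: commuting with the collision.} Let $\Pi'_{m,x}\le\Pi_{m,x}$ require in addition that every cell to the right of $x$ lie in $\mathbb C1\oplus\fs$. This projection commutes with $\cG$. Replace the two single markers of each cell by the basis $e_1,\nabla$. A basis vector in the range of $\Pi_{m,x}-\Pi'_{m,x}$ then has a cell carrying $\nabla$, followed by fewer than $m$ markers. Hence, for $\|A\|\le1$,
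\begin{equation}\label{comm}
\sum_{t<T}\big|w_m(A,\cG F_t)-w_m(\cG^{-1}A\cG,F_t)\big|\le\sum_{k<m}R_k ,
\end{equation}
which is small. The distance $d$ from $x$ to the last occupied cell is preserved by $\cG$. So \eqref{comm} still holds, up to a factor $2$, if we insert in $w_m$ the function
\[
\vartheta(d)=1+(1+d)^{-1}\in[1,2].
\]

\emph{Step 2: $X_m$, $Y_m$ and $\sum_tw_m(\Em+\Ab,F_t)$ are small.} Let $m=0$. The shift maps $\Out_0^+$ into $\Out_0$, and all the weight of $\cU F_t$ on $\Out_0$ is discarded. Also $F_t$ vanishes on $\In_0$, so $\cG F_t$ vanishes on $\In_0^+$ by (A2). Since $\Em\le\cG^{-1}(1-E_b)\cG$ and $\Ab\le1-E_c$, the claim follows.

Let $m\ge1$. Let $W(F)$ and $W^+(F)$ be the sums of $\vartheta(d(s))|F(s)|^2$ over $\Out_m$ and $\Out_m^+$. By Step 1,
\begin{equation}\label{lyap1}
W^+(\cG F_t)-W(F_t)\ge w_m(\Em,F_t)-\varepsilon_t,
\end{equation}
where $\sum_t\varepsilon_t$ is small. Now take $s\in\Out_m^+$, with head $x$. The shift takes its rightmost $b$-factor to a cell $\ge x+3$. This cell is the head of $\cS s$, and it contains only $b$-factors and markers. If the $b$-factor has not reached any of the last $m$ markers, then $\cS s\in\Out_m$ and $d(\cS s)\le d(s)-2$, because the last cell moves by one. In that case $\vartheta$ increases by at least $(1+d(s))^{-2}$. Otherwise $\cS s$ has level less than $m$. By $(\star)$ and the induction hypothesis, the total weight of such $s$ is small. Therefore
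\begin{equation}\label{lyap2}
W(F_{t+1})-W^+(\cG F_t)\ge
\sum_{s\in\Out_m^+}\frac{|\cG F_t(s)|^2}{(1+d(s))^2}
+\sum_{s\notin\Out_m^+,\ \cS s\in\Out_m}|\cG F_t(s)|^2-\varepsilon'_t ,
\end{equation}
with $\sum_t\varepsilon_t'$ small. Add \eqref{lyap1} and \eqref{lyap2} and sum over $t$. The left side telescopes, and $W(F_T)\le2\cE$. This bounds the emission and the outgoing parts of $X_m$ and $Y_m$.

For the incoming parts, define $\tilde W,\tilde W^+$ with $\In_m,\In_m^+$ and run the argument backwards. Step 1 gives \eqref{lyap1} for $\tilde W(F_t)-\tilde W^+(\cG F_t)$, with $\Ab$ in place of $\Em$. If $\cS s\in\In_m$, there are two cases. Either $s\in\In_m^+$ and $d(s)\le d(\cS s)-2$. Or $s$ has level $k<m$, and then it is counted in $X_k$ or its head lies in the range of $Q^+$. Hence, up to errors with a small sum,
\[
\tilde W^+(\cG F_t)-\tilde W(F_{t+1})\ge
c\sum_{s\in\In_m^+}\frac{|\cG F_t(s)|^2}{(1+d(s))^2}
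+c\sum_{s\in\In_m^+,\ \cS s\notin\In_m}|\cG F_t(s)|^2 .
\]
We sum over $t$ and use $\tilde W(F_0)\le2\cE$.

\emph{Step 3: $R_m$ is small.} By Step 2 and Lemma \ref{onesite}, $\sum_tw_m(OE_c,F_t)$ is small. Next, $w_m(ZE_b,\cG F_t)$ is the weight on the monomials $s$ of level $m$ whose head $x$ has two odd slow factors and no $b$-factor. Suppose the shift takes no $b$-factor beyond the cell $x+1$. Then this cell is the head of $\cS s$. It has exactly one odd slow factor and no $c$-factor, and the level is $m$ or $m-1$. These $s$ have small total weight, by the bound just obtained or by $R_{m-1}$. For the other $s$, remark $(\star)$ applies. The level is less than $m$ if the new head contains a marker, and at most $m$ otherwise. So their total weight is small by induction and Step 2. Thus $\sum_tw_m(ZE_b,\cG F_t)$ is small. The second inequality of Lemma \ref{onesite} and \eqref{comm} now show that $R_m$ is small.
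\end{proof}

Call a monomial \emph{low} if it is a product of at most three markers. Let $\ell(s)$ be one plus the distance between its first and last occupied cells. A \emph{move} $s\to s'$ replaces a marker $\hn_y$ by $\hn_{y+1}$. We require that the edge $y+1$ be free, that $\hn_y$ lie in a cell to the right of the head (if any), that at most two markers lie to its right, and that $s\ne\hn_y$.

\begin{cor}\label{hardy}
For every solution,
\begin{align}
\sum_{t<T}\sum_x\big(|J(x,t)|^2+|K(x,t)|^2\big)&\le C\cE,\label{JK}\\
\sum_{t<T}\ \sum_{\text{moves }s\to s'}|\cG F_t(s')-\cG F_t(s)|^2&\le C\cE,\label{grad}\\
\sum_{t<T}\ \sum_{s\text{ not low}}\ell(s)^{-2}|\cG F_t(s)|^2&\le C\cE.\label{H}
\end{align}
\end{cor}
\begin{proof}
The numbers $(K\mp J)/\sqrt2$ are the coefficients of $\nabla$ in $F_t$ and $\cG F_t$. So $R_0$ controls \eqref{JK}.

Consider a move. If $y,y+1$ are in one cell at time $t$, then $s'-s$ carries $\sqrt2\,\nabla$ in this cell, followed by at most two markers. These terms are controlled by $R_0+R_1+R_2$. Otherwise $y,y+1$ are in one cell at time $t+1$. If no $b$-factor of $\cS s$ lies in that cell or beyond, the same argument applies to $\cS(s'-s)$. If one does, then $\cS s$ and $\cS s'$ have level at most $2$, and smaller than that of $s$ and $s'$. By $(\star)$ both terms are controlled separately. Each monomial occurs in a bounded number of moves, so \eqref{grad} follows.

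After a collision, a monomial of level $m$ belongs to $\Out_m^+\cup\In_m^+$ or has its head in the range of $Q^+$. Since $\ell\ge1+d$, the terms of \eqref{H} of level at most $2$ are controlled by Proposition \ref{levels}. Any other monomial in \eqref{H} is $s_0\,\hn_{y_3}\hn_{y_2}\hn_{y_1}$ with $s_0\ne1$. Here $y_3<y_2<y_1$, and $y_3$ ranges over the edges to the right of all factors of $s_0$ and of its head. For fixed $s_0$, the three gaps form a point $g\in\N^3$, with $1+|g|\le C\ell$. A unit step of $g$ is a succession of at most three moves. For finitely supported $f$ on $\Z^3$ we have the Hardy inequality \cite{KPP}
\[
\sum_g\frac{|f(g)|^2}{(1+|g|)^2}\le C\sum_{|g-g'|=1}|f(g)-f(g')|^2 ,
\]
and it holds on $\N^3$ by even reflection. We apply it for each $s_0$ and $t$, and use \eqref{grad}.
\end{proof}

\section{Thermalization of the Sample}\label{secsample}

The estimates above already determine the orders of magnitude in a finite sample.

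\begin{thm}\label{therm}
i) If $\delta=0$, then for every initial state of the sample
\[
\|\mu_t-\omega|_{\rm sample}\|\le C^Le^{-ct/L^2}.
\]
ii) For each $L$ and all small enough $|\delta|$, there is a unique state of period two. It attracts all initial states and is analytic in $\delta$. Let $\mathsf g_L$ be the derivative at $\delta=0$ of its flux of slow particles per unit time. Then $c/L\le\mathsf g_L\le C/L$ for large $L$.
\end{thm}
\begin{proof}
Take a solution in the sample with $\epsilon=0$. Then $\cE\le3\|F_0\|^2$ for all $T$. We claim that
\begin{equation}\label{poinc}
\sum_{t\ge0}\|F_t\|^2\le CL^2\|F_0\|^2 .
\end{equation}
The weight of $\cG F_t$ on level $0$ is controlled by $R_0+Y_0$. In any other monomial except a single marker, the last marker can be taken out of the sample by at most $L+1$ moves, and there $\cG F_t$ vanishes. So \eqref{grad} and the one-dimensional Poincar\'e inequality bound this part by $CL^2\cE$. For single markers we follow the rays of velocity $\pm1$, along which $u$ changes by $\pm K$. The squares of the values that leave the sample sum to at most $\|F_0\|^2$. Hence \eqref{JK} gives the same bound, and \eqref{poinc} follows.

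Since $\|F_t\|$ is non-increasing, \eqref{poinc} shows that it is halved within time $CL^2$. By Lemma \ref{lp}, $\cT^L$ annihilates the outgoing monomials, and its range is orthogonal to the incoming ones. Hence on $1^\perp$,
\[
\|\cT^{t+2L}\|\le\|(P\cT)^tP\|\le Ce^{-ct/L^2}.
\]
Any state of the sample has $\|F_0\|\le C^L$, and $\|\mu_t-\omega|_{\rm sample}\|\le\|F_t-1\|$. This proves i).

At $\delta=0$, the eigenvalue $1$ of two steps of \eqref{ris} is therefore simple, and the rest of the spectrum lies in the open unit disk. The first claims of ii) follow by perturbation theory. By \eqref{ris} and Lemma \ref{lp}, the closed part of $\sqrt{\rho(1-\rho)}\,\partial_\delta F_t|_{\delta=0}$ is the periodic solution with $\epsilon=1$. For this solution $u$ is the derivative of the density, and is real. By particle conservation $J$ is the same at all sites. Each site has one collision per period, so $\mathsf g_L=J/2$.

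In each period the values $1$ and $0$ enter on the left and on the right, and the values $1-J$ and $J$ leave. The discarded weight in \eqref{budget} is thus $1-(1-J)^2-J^2=2J(1-J)$ per period. Letting $T\to\infty$ in \eqref{JK}, and following a ray through the sample, we obtain
\begin{equation}\label{ohm}
LJ^2+\sum_{x=1}^LK(x)^2\le CJ(1-J),\qquad \sum_{x=1}^LK(x)=J-1 .
\end{equation}
The first relation gives $0\le J\le C/L$. With the second it gives $(1-J)^2\le CLJ(1-J)$, so $J\ge c/L$.
\end{proof}

\begin{rem}\label{disorder}
Translation invariance has not been used so far. We may compose the collision at each site with arbitrary phases $e^{i\sum_\alpha\theta_{x,\alpha}n_{x,\alpha}}$. These are diagonal in the monomials, so the constants in Lemma \ref{onesite} and Theorem \ref{therm} do not change.
\end{rem}

\section{The Diffusion Constant}\label{secD}

We show next that on large scales the flux is a fixed multiple of the gradient. A \emph{class} is a non-constant monomial modulo translations $\tau_x$, represented with its first cell at $0$. Both $\cG$ and $\cS$ act on functions of classes, and $\cG$ preserves the finite dimensional blocks of given $\ell$. Let $\Sigma$ project both end cells on $\fs$. It commutes with $\cG$. For a function $\varphi$ of classes, $J(\varphi)$ and $K(\varphi)$ are defined as before from the values of $\varphi$ and $\cG\varphi$ on the two single markers of a cell.

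A \emph{corrector} is a function $\varphi$ that vanishes outside the closed classes and satisfies
\begin{gather}
\varphi=\cS\cG\varphi\quad\text{on all closed classes other than single markers},\label{c1}\\
\|(1-\Sigma)\varphi\|<\infty,\qquad
\sum_{\ell(s)\le R}|\varphi(s)|^2\le C_\varphi R^2\log R\quad(R\ge2).\label{c2}
\end{gather}
A \emph{box} $B$ is the set of points $(x,t)$, $x\in\Lambda_t$, of a rectangle with $0\le t\le T-2$. It has \emph{margin} $R$ if both sides have length at least $R$ and, in the sample, its distance to the two ends is at least $R$.

\begin{lem}\label{compact}
Take a sequence of solutions and boxes $B_n$ whose margins tend to infinity, with budgets $\cE_n\le C|B_n|$. Along a subsequence, the averages of $J$ and $K$ over $B_n$ converge to $J(\varphi)$ and $K(\varphi)$ for some corrector $\varphi$.
\end{lem}
\begin{proof}
Let $\varphi_n(s)$ be the average of $F_t(\tau_xs)$ over $B_n$. This averaging commutes with $\cG$. The indicator function of the products of $k$ markers is invariant under $\cG$, $\cS$ and $\Sigma$. We subtract multiples of these indicators, for $k=1,2,3$, so that $\Phi_n=\cG\varphi_n$ vanishes at one fixed product of each degree. This does not change $J$ or $K$. By Jensen's inequality and Section \ref{secends}, uniformly in $n$,
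\begin{multline}\label{unif}
\|(1-\Sigma)\varphi_n\|^2+\sum_{s\text{ not low}}\frac{|\Phi_n(s)|^2}{\ell(s)^2}
+\sum_{s\sim s'}|\Phi_n(s)-\Phi_n(s')|^2\\
+\sum_{s\text{ low}}|\Phi_n(s)-\varphi_n(s)|^2\le C .
\end{multline}
The first term is controlled by $R_0$ and its mirror image. In the third, $s\sim s'$ means that both are products of two, or of three, markers, and that corresponding markers are at distance at most $2$. Such products are joined by a bounded number of moves, made forwards or backwards. For the last term, expand in the basis $e_1,e_2,\nabla$. Vectors without $\nabla$ are fixed by $\cG$, and the others are controlled by $R_0+R_1+R_2$.

The products of two markers are parametrized by $\{0,1\}\times\N$, and those of three by $\{0,1\}\times\N^2$. By Cauchy--Schwarz, $|\Phi_n(s)|^2\le C\ell(s)$ in the first case. In the second, $|\Phi_n(s)|^2\le C\log(1+\ell(s))$. This uses the effective resistance bound on $\N^2$ \cite[Chapter 2]{LyP}, which reads
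\[
|f(g)-f(0)|^2\le C\log(2+|g|)\sum_{|g'-g''|=1}|f(g')-f(g'')|^2 .
\]
There are $O(R)$ and $O(R^2)$ such classes with $\ell\le R$. Together with \eqref{unif} and \eqref{JK}, this gives \eqref{c2} uniformly in $n$. We let $\varphi$ be a pointwise limit along a subsequence.

It remains to prove \eqref{c1}. Fix a closed class $s$ that is not a single marker, and let $\Delta_n(s)=(\cS\Phi_n-\varphi_n)(s)$. By the evolution equation, for large $n$, $\Delta_n(s)$ is the change in the average of $F_t(\tau_xs)$ when $B_n$ is translated by $(v,1)$. Here $v$ is the displacement of the first cell in the shift that produces $s$.

Let $f$ be a monomial that is not low, or the difference of two products of $k$ markers, $k\in\{2,3\}$. Then $\cG f$ is orthogonal to the three indicators above. It is thus a finite combination of vectors of the same two kinds and of $\nabla$. Corollary \ref{hardy} gives
\[
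\sum_{x,\,t<T}|\langle\tau_xf,F_t\rangle|^2\le C_f\cE_n .
\]
By Cauchy--Schwarz, a fixed translation of $B_n$ changes the average of $\langle\tau_xf,F_t\rangle$ by $o(1)$. Hence $\Delta_n(s)\to0$ if $s$ is not low. Also $\Delta_n(s)-\Delta_n(s')\to0$ for low $s,s'$ with the same degree and the same $v=\pm1$. Each of these families is infinite. The last two terms of \eqref{unif} bound the sum of $|\Delta_n|^2$ over it, uniformly in $n$. So $\Delta_n(s)\to0$ for low $s$ as well.
\end{proof}

The next lemma expresses the absence of backflow from infinitely long monomials.

\begin{lem}\label{wronski}
Let $\varphi$ be a corrector, and let $\psi$ be a corrector of the reversed walk. Let $J',K'$ be the flux and gradient of $\psi$ for that walk. Then
\[
J(\varphi)\,\overline{K'}=K(\varphi)\,\overline{J'} .
\]
\end{lem}
\begin{proof}
For a monomial with last cell $x$, put $y_+=x+\hf$ if that edge is occupied, and $y_+=x-\hf$ otherwise. Define $y_-$ symmetrically at the first cell. Let $\chi$ be multiplication by $\chi_0((y_+-y_-)/R)$, where $\chi_0$ is Lipschitz, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. With $\Phi=\cG\varphi$ and $\Psi=\cG^{-1}\psi$, consider the finite sum
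\begin{equation}\label{pair}
\langle\psi,[\chi,\cG]\varphi\rangle=\langle\psi,\chi\Phi\rangle-\langle\Psi,\chi\varphi\rangle .
\end{equation}

We claim that the term $s$ of the first product cancels the term $\cS s$ of the second, unless $s$ is a single marker. By \eqref{c1} for the two walks, both terms vanish unless $\Phi(s)\Psi(\cS s)\ne0$. Suppose this product is non-zero. The last cell of $\varphi$ has no $c$-factor, so by (A2) the last cell of $s$ is not pure $c$. Likewise the last cell of $\cS s$ is not pure $b$. It follows that the last cell of $s$ has no $b$-factor, and therefore contains a slow factor. The rightmost slow factor then also lies in the last cell of $\cS s$, which has no $c$-factor. The first cell is treated symmetrically. Thus $\cS s$ is closed, $s$ is closed for the reversed walk, and $\chi(s)=\chi(\cS s)$, since slow factors do not move. By \eqref{c1} the two terms are equal.

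Only the single markers remain. Their components along $e_1$ cancel. With $J=J(\varphi)$ and $K=K(\varphi)$, their components along $\nabla$ give
\[
\langle\psi,[\chi,\cG]\varphi\rangle
=\hf\overline{(K'-J')}(K+J)-\hf\overline{(K'+J')}(K-J)=J\overline{K'}-K\overline{J'} .
\]

We now estimate the commutator. It vanishes outside the blocks with $R/2\le\ell\le4R$, and has norm at most $C/R$. Moreover $\Sigma[\chi,\cG]\Sigma=0$. Indeed, $\chi$ acts only on the end cells, whereas on the range of $\Sigma$ the collision acts only on the interior cells. Write $\|\cdot\|_R$ for the norm on these blocks. By \eqref{c2}, the modulus of \eqref{pair} is at most
\[
\frac CR\Big(\|(1-\Sigma)\psi\|_R\|\varphi\|_R+\|\psi\|_R\|(1-\Sigma)\varphi\|_R\Big)\le C'\eta_R\sqrt{\log R},
\]
where $\eta_R=\|(1-\Sigma)\psi\|_R+\|(1-\Sigma)\varphi\|_R$. Since $\sum_n\eta_{2^n}^2<\infty$, we have $\liminf_nn\,\eta_{2^n}^2=0$. The value of \eqref{pair} does not depend on $R$, so it is zero.
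\end{proof}

\begin{thm}\label{local}
There is a constant $D\in(0,\infty)$ with the following property. For every $\varepsilon>0$ there is $R$ such that, for every solution and every box $B$ of margin $R$,
\[
\Big|\sum_{(x,t)\in B}\big(J(x,t)+2DK(x,t)\big)\Big|\le\varepsilon\sqrt{|B|\,\cE}.
\]
\end{thm}
\begin{proof}
Take the periodic solution of Section \ref{secsample} for the reversed walk, multiplied by $L$. Use the box $[L^{1/4},L-L^{1/4}]\times[0,T-2]$, with $T$ large depending on $L$. Its budget is at most $CLT$. By \eqref{ohm}, the average of $K$ tends to $-1$ and that of $J$ stays in $[c,C]$. Lemma \ref{compact} gives a reversed corrector with $K'=-1$ and $J'\in[c,C]$. Put $D=J'/2$. By Lemma \ref{wronski}, every corrector $\varphi$ satisfies $J(\varphi)+2DK(\varphi)=0$.

If the statement failed, there would be counterexamples with margins tending to infinity. They have $\cE>0$ by \eqref{JK}, and we may normalize them so that $\cE=|B|$. Lemma \ref{compact} would then give a corrector with $|J(\varphi)+2DK(\varphi)|\ge\varepsilon$.
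\end{proof}

\section{Fick's Law and the Heat Equation}\label{secmacro}

\begin{thm}\label{fick}
The conductance of the sample satisfies $\lim_{L\to\infty}L\,\mathsf g_L=D$. In the periodic state, the derivative at $\delta=0$ of the slow density on the edge $y$ is $1-y/L+o(1)$, uniformly in $y$.
\end{thm}
\begin{proof}
The periodic solution has budget at most $CT/L$ for large $T$. Apply Theorem \ref{local} to the boxes $[R,x]\times[0,T-2]$ and let $T\to\infty$. By \eqref{ohm}, any $O(R)$ sites contribute $O(RL^{-1/2})$. Hence, uniformly in $x\le L$,
\[
xJ+2D\sum_{x'\le x}K(x')=o(1).
\]
For $x=L$ this gives $LJ\to2D$, by \eqref{ohm}. In general it gives $u^+(x+\hf)=1+\sum_{x'\le x}K(x')=1-x/L+o(1)$. The other values of $u$ in the cell $x$ differ from this one by $O(L^{-1/2})$.
\end{proof}

We turn to the closed system on the whole line. For $x\in\Lambda_t$, let
\[
S(x,t)=\frac{\omega(N_x(t)N_0)-4\rho^2}{2\rho(1-\rho)}=\langle\tau_xe_1,\cU^te_1\rangle .
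\]
This is also the normalized excess density at time $t$, when $\omega$ is conditioned on the occupation of a randomly chosen slow mode at the origin. We have $\sum_xS(x,t)=1$. Convolution by $S(\cdot,t)$ is a compression of a unitary, so its Fourier transform is bounded by $1$.

\begin{thm}\label{heat}
For every continuous $g$ with integrable Fourier transform,
\begin{equation}\label{gauss}
\lim_{t\to\infty}\sum_xS(x,t)\,g(x/\sqrt t)=\int g(\xi)\,\frac{e^{-\xi^2/4D}}{\sqrt{4\pi D}}\,d\xi .
\end{equation}
Moreover,
\begin{equation}\label{msd}
\lim_{t\to\infty}\frac1{2t}\sum_xx^2S(x,t)=D .
\end{equation}
\end{thm}
\begin{rem}
Let $j_x=n_{x,+}-n_{x,-}$ and $\mathsf C(t)=\sum_x\omega(j_x(t)j_0)/\omega(j_0^2)$. The usual sum rule reads $\sum_xx^2S(x,T)=\sum_{0\le t,t'<T}\mathsf C(t-t')$. So \eqref{msd} is the Green--Kubo formula $D=\hf\sum_{t\in\Z}\mathsf C(t)$, with Ces\`aro summation.
\end{rem}
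\begin{proof}
For a real profile $p$ on $2\Z$, consider the solution on the line with
\[
F_0=\sum_xp(x)(\hn_{x-1/2}+\hn_{x+1/2}).
\]
By Lemma \ref{lp}, its $u_t$ is that of the unitary evolution, and the cell averages of $u_t$ are $S(\cdot,t)*p$. Its budget is $\cE=\|u_0\|^2-\|u_T\|^2$.

Take $p(x)=h(x/L)$ with $h\in C_c^\infty$, so that $\cE\le CL$ for all $T$. For $f\in C_c^\infty$, put
\[
I_L(f,\tau)=L^{-1}\sum_yf(y/L)\,u_{\lfloor\tau L^2\rfloor}(y).
\]
Particle conservation and \eqref{JK} give
\begin{equation}\label{weak}
I_L(f,\tau)-I_L(f,0)=L^{-2}\sum_{t<\tau L^2}\sum_xf'(x/L)J(x,t)+o(1).
\end{equation}
By \eqref{JK} the right side is asymptotically $\hf$-H\"older continuous in $\tau$, and $|I_L(f,\tau)|\le C\|f\|_2+o(1)$. We approximate $f'$ by step functions, using \eqref{JK} for the error. Theorem \ref{local}, applied to boxes with sides of order $L$ and $L^2$, then allows us to replace $J$ by $-2DK$ in \eqref{weak}.

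Now $K(x,t)=u_{t+1}(x+\hf)-u_t(x-\hf)$, and we sum by parts along the rays. By \eqref{JK} we may replace $u_t(x-\hf)$ by its cell average. This yields
\[
\sum_{t<\tau L^2}\sum_xf'(x/L)K(x,t)=-\hf\sum_{t<\tau L^2}I_L(f'',t/L^2)+O(L).
\]
Every limit point of $I_L$ is therefore a weak solution of $\partial_\tau u=D\partial_\xi^2u$, bounded in $L^2$, with initial value $h$. This solution is unique, so $I_L$ converges to it.

Choose $L=\sqrt t$ and $g(\zeta)=\int f(\xi+\zeta)h(\xi)\,d\xi$. The Riemann sums for $g$ converge faster than any power of $L$, and $\sum_x|S(x,t)|\le CL$ by the finite speed of propagation. Hence $I_L(f,1)=\sum_xS(x,t)g(x/L)+o(1)$, which proves \eqref{gauss} for these $g$. Their Fourier transforms span a dense subspace of $L^1$. As the Fourier transform of $S$ is bounded by $1$, \eqref{gauss} follows in general.

For \eqref{msd}, take $p(x)=\max(0,A-|x|)$ with $A\gg T$. By particle conservation and \eqref{JK},
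\[
\cE\le2\langle u_0,u_0-u_T\rangle\le C\sum_{t<T}\ \sum_{|x|\le A+2}|J(x,t)|\le C\sqrt{AT\cE},
\]
so $\cE\le CAT$. On $[-2A/3,-A/3]$, the flux and gradient agree up to time $T$ with those of the profile $p(x)=x$. For that profile $J(x,t)=J_t$ and $K(x,t)=K_t$ do not depend on $x$. Theorem \ref{local} and \eqref{JK} give
\[
\sum_{t<T}(J_t+2DK_t)=o(T),\qquad \gamma_T:=K_T-J_T=O(\sqrt T).
\]
Following the two rays from the origin, and using $u_T(y+2)=u_T(y)+2$, we find
\[
2\sum_{t<T}K_t=u_T(T-\hf)-u_T(-T+\hf)=2T-\gamma_T .
\]
Hence $\sum_{t<T}J_t=-2DT+o(T)$.

Finally let $u^0,J^0$ belong to the profile $p=\delta_0$. Constant profiles are stationary, so by superposition
\[
J_t=-\sum_xxJ^0(x,t),\qquad \gamma_T=-\sum_xx\big(u_T^0(x+\hf)-u_T^0(x-\hf)\big).
\]
We compute $\sum_yy^2u^0_T(y)$ in two ways. Particle conservation gives $\hf-2\sum_{t<T}J_t$. Grouping the edges in cells gives $2\sum_xx^2S(x,T)+\hf-\gamma_T$. Comparing the two proves \eqref{msd}.
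\end{proof}

\subsection{Application to Walks with Density Interactions}

We now check the assumptions for the walk \eqref{example}.

\begin{prop}\label{hubbard}
Let $M\notin\pi\Z$. Suppose that $q_{\beta+}\ne q_{\beta-}$ for some $\beta\in I_b$, and $q_{\gamma+}\ne q_{\gamma-}$ for some $\gamma\in I_c$. Then \eqref{example} satisfies (A1)--(A3) for all coins $C_b,C_c$ and all real $\lambda$ outside a set without accumulation points. In particular it does so for all small $\lambda\ne0$.
\end{prop}
\begin{proof}
Assumption (A1) is clear. Conjugation by the coins commutes with $E_b,E_c,P_b,P_c$ and fixes the slow operators, so we may drop the coins. Then
\[
G=\sum_{\eta,\xi}|\eta\rangle\langle\eta|\,|\xi\rangle\langle\xi|\,G_{\eta\xi},
\]
where $\eta,\xi$ are the occupation configurations of $b$ and $c$, and the $G_{\eta\xi}$ are number conserving slow unitaries. Conjugation by $G^{\pm1}$ multiplies $|\eta\rangle\langle\eta'|$ by an operator of the other flavours, which is $1$ if $\eta=\eta'$. As $E_b$ removes the terms with $\eta\ne\eta'$, we get $E_b\cG^{\pm1}B=\omega(B)$ for every $B$ in the $b$-algebra. The same holds for $c$, which proves (A2).

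Let $E_cf=f$ and $E_b\cG f=\cG f$. Then $f=\sum_\eta|\eta\rangle\langle\eta|f_\eta$ and $\cG f=\sum_\xi|\xi\rangle\langle\xi|g_\xi$, with slow operators satisfying
\[
g_\xi=G_{\eta\xi}f_\eta G_{\eta\xi}^*\qquad\text{for all }\eta,\xi .
\]
Denote the empty configuration by $0$, and those with one particle in the mode $\beta$ or $\gamma$ by $\beta$ or $\gamma$. Then $f_0$ commutes with $G_{0\gamma}^*G_{\beta\gamma}G_{\beta0}^*G_{00}$. Put
\[
r(\theta)=e^{-i(M\sigma_x+\theta\sigma_z)},\qquad
\theta=\tfrac\lambda2(q_{\beta+}-q_{\beta-}),\qquad \theta'=\tfrac\lambda2(q_{\gamma+}-q_{\gamma-}).
\]
Up to an overall phase, this product is the identity on $N_a\in\{0,2\}$, and on $N_a=1$ it equals
\[
r(\theta')^{-1}r(\theta+\theta')r(\theta)^{-1}r(0)\in SU(2).
\]
Let $p(\theta)=r(\theta)r(0)^{-1}$. If $p(\theta+\theta')\ne p(\theta')p(\theta)$, the matrix above is not the identity, so it has no eigenvalue $1$. Then $f_0$, and with it $f$, commutes with $(-1)^{N_a}$.

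If moreover $\cG f$ commutes with $n_\pm$, then $g_0$ and $g_\gamma$ are diagonal, and on $N_a=1$ they are conjugate by $p(\theta')$. If $p(\theta')$ is neither diagonal nor antidiagonal, $g_0$ is a function of $N_a$, and $f=g_0$. The remaining cases of (A3) lead to the same conditions with $\theta,\theta'$ exchanged, or for transposed matrices.

Each condition fails only on the zero set of a real analytic function of $\lambda$. So it suffices to check them for small $\lambda\ne0$. With $\nu=\sin M/M$, we have $p(0)=1$ and $p'(0)=-i\nu\sigma_ze^{iM\sigma_x}$. The latter has non-zero off-diagonal entries, and its square is $-\nu^2$. Also
\[
p(\theta+\theta')-p(\theta')p(\theta)=\theta\theta'\big(p''(0)+\nu^2\big)+O(\lambda^3).
\]
If $p''(0)=-\nu^2$, then $r''(0)=-\nu^2r(0)$. Since ${\rm tr}\,r(\theta)=2\cos\sqrt{M^2+\theta^2}$, taking traces gives $M=\sin M\cos M$. This is impossible for $M\ne0$.
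\end{proof}

Transport of a fast flavour with two velocities is also normal, although for it we obtain bounds and not a limit. Let $I_b=\{1,2\}$ with $v_1\ne v_2$. After subtraction of the mean drift, its current is proportional to $z=n_1-n_2$. Put
\[
\mathsf C_b(t)=\sum_x\omega(z_x(t)z_0)/\omega(z_0^2),\qquad \zeta=|(C_b)_{11}|^2-|(C_b)_{12}|^2 .
\]
For $\sigma=a_1^*a_2$ we have $e^{-iH}\sigma e^{iH}=Y\sigma$, with $Y$ a unitary of the other flavours. Let $\kappa=|\omega(Y)|$. Then $\kappa<1$ unless $Y$ is a scalar.

\begin{prop}\label{fast}
If $|\zeta|<1$ and $\kappa<1$, all limit points of $T^{-1}\sum_{0\le t,t'<T}\mathsf C_b(t-t')$ lie between
\[
\frac{1+\zeta}{1-\zeta}\cdot\frac{1-\kappa}{1+\kappa}\qquad\text{and}\qquad
\frac{1+\zeta}{1-\zeta}\cdot\frac{1+\kappa}{1-\kappa}.
\]
\end{prop}
\begin{proof}
We work in $\ell^2$ of the classes. Put $\mathcal V=\cG\cS$ and $\cG=\mathcal C\mathcal D$, where $\mathcal C$ is the action of the fast coins. Let $\mathfrak m$ be the span of the one-cell monomials that contain both a $b$-factor and a factor of another flavour. It is invariant under $\mathcal C$. For $w\in\mathfrak m$, the vector $\cS w$ has a pure $b$ last cell and no $b$-factor in its first cell. By (A2) this persists under $\cU$. Hence $\mathcal V^tw$ has no one-cell component for $t\ge1$, and the vectors $\mathcal V^tw$ are mutually orthogonal. By time reversal, so are the vectors $\mathcal V^t\cG w$.

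With $k=\omega(Y)$, we have $\mathcal D\sigma=k\sigma+w'$ and $\mathcal D^{-1}\sigma=\bar k\sigma+w$. Here $w,w'\in\mathfrak m$ have squared norm $(1-\kappa^2)\|\sigma\|^2$. It follows that
\[
(1-\kappa^2)\sigma=\bar kw'+\mathcal Dw .
\]
A similar identity holds for $\sigma^*$, with vectors orthogonal to $w,w'$. Next, $\cS z=\mathcal Dz=z$ and $\mathcal C^{-1}z=\zeta z+z^\perp$, where $z^\perp$ is a combination of $\sigma,\sigma^*$ with $\|z^\perp\|^2=(1-\zeta^2)\|z\|^2$. Therefore
\[
z-\zeta\mathcal Vz=\mathcal Cz^\perp=w_1+\cG w_2,\qquad
\|w_1\|=\kappa\|w_2\|,\quad \|w_2\|^2=\frac{1-\zeta^2}{1-\kappa^2}\|z\|^2,
\]
with $w_1,w_2\in\mathfrak m$. Apply $\sum_{t<T}\mathcal V^t$. The left side becomes $(1-\zeta)\sum_{t<T}\mathcal V^tz+O(1)$. The right side has norm between $\sqrt T(1-\kappa)\|w_2\|$ and $\sqrt T(1+\kappa)\|w_2\|$. Since $\|\sum_{t<T}\mathcal V^tz\|^2=\|z\|^2\sum_{t,t'}\mathsf C_b(t-t')$, the claim follows.
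\end{proof}

For six internal states with velocities $\pm1,\pm3,\pm5$ and generic parameters, all three flavours thus have normal transport, and each is scattered only by the other walkers. Finally, let us add independent uniform phases as in Remark \ref{disorder}. At $\lambda=0$ the slow walkers are then dynamically localized \cite{JM}. For every small $\lambda\ne0$ and every realization of the phases, Theorem \ref{therm} gives instead a conductance of order $1/L$. It was observed in \cite{HJ} that localization does not prevent a finite sample from thermalizing. Here the collisions remove the localization itself.

\end{document}
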